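\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}

\title{The minimal models of Humbert surfaces of large prime discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F41, 14G35, 14J29}

\begin{document}

\begin{abstract}
We find the minimal model of the Humbert surface of discriminant $p$ for every prime $p \equiv 1 \, (4)$ above $10^4$, and we give a closed formula for its Chern number $K^2$. The main tool is a positive identity between Hirzebruch--Zagier curves, obtained from the relations that Borcherds products impose on them.
\end{abstract}

\maketitle

\section{Introduction}

This note is about finding the minimal models of Humbert surfaces. The Humbert surface $H_p$ is the locus of principally polarized abelian surfaces with real multiplication by the integers of $K = \mathbb{Q}(\sqrt{p})$. It is birational to the quotient of the Hilbert modular surface of $K$ by the involution $\sigma(\tau_1,\tau_2) = (\tau_2,\tau_1)$. Hirzebruch \cite{H2} placed these quotients in the Enriques--Kodaira classification and showed that all but finitely many are of general type. He and Van de Ven \cite{HV2} identified some of the minimal models, such as the one for $p = 313$. It is easy to write down exceptional curves on these surfaces. The difficulty is to show that none have been missed, and as far as we know this has been done for only finitely many $p$. \\

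The same difficulty arises for the Hilbert modular surfaces themselves, where it is the subject of a conjecture of Hirzebruch, Van de Ven and Zagier (\cite{HV1}, \cite{HZ2}). The usual approach there is to look for a pluricanonical divisor supported on modular curves and resolution curves; see \cite{GV}, \cite{He} and chapter VII of \cite{G}. We follow that strategy too. The quotient needs more, however. An $m$-canonical form on it is a modular form of weight $2m$ which also vanishes to order $m$ along the fixed curves of $\sigma$, and one of these curves has volume $(p+1)/12$. \\

We prove that for every prime $p \equiv 1 \, (4)$ with $p > 10^4$, the minimal model $W$ of $H_p$ is reached by contracting certain resolution curves together with those Hirzebruch--Zagier curves $F_M$,
$$M \in \{1,2,3,4,5,6,7,8,9,10,11,12,14,15,16,20,24,26,36\},$$
which satisfy the splitting conditions in Table 1 (Proposition \ref{main}). Its Chern number is
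\begin{equation}\label{K2}
\begin{aligned} K_W^2 &= 2\zeta_K(-1) - \frac{5(p-17)}{24} - \frac{l(p)}{2} + \frac{5h(-3p)}{12} + \frac{h(-4p)}{4} \\ &\quad + \frac{1 + \chi(3)}{12} + \Big\lfloor \frac{\sqrt{p}-1}{2} \Big\rfloor + \sum_M n_M. \end{aligned}
\end{equation}
Here $\chi = \left(\frac{\cdot}{p}\right)$, $h$ is the class number, $l(p)$ is the sum of the divisor counts $\sigma_0(\frac{p-j^2}{4})$ over odd $j$ with $0 < j < \sqrt{p}$, and the integers $n_M \le 4$ are listed in the table. Exceptional curves of this kind already drive the classification in \cite{H2}. What is new is that the list is complete. \\

The result does not cover primes below $10^4$ or composite discriminants. The bound probably reflects the method rather than the geometry, since \eqref{K2} also gives the known value for $p = 313$. Does \eqref{K2} hold whenever $H_p$ is of general type? \\

Finding a single Borcherds product that vanishes often enough would mean solving a system of roughly $p/24$ linear equations in nonnegative numbers. We avoid this by using all Borcherds products at once. Their divisors make the generating series of Hirzebruch--Zagier curves modular, and evaluating its transformation law at the point $ip^{-1/4}$ writes the class of modular forms as an infinite sum of curves with positive coefficients. (Poisson summation is used in a similar way in linear programming bounds, as in \cite{CE}.) It follows that every exceptional curve is modular or a resolution curve, and those can be examined directly.

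\section{Hilbert modular surfaces}

Throughout, $p \equiv 1 \, (4)$ is a prime with $p > 10^4$. The facts in sections 2.1 to 2.3 are classical, and we take them from \cite{H1}, \cite{HZ1} and chapters II, IV, V of \cite{G}. \\

\textbf{2.1 The surface.} The field $K$ has odd class number and a fundamental unit $\varepsilon$ with $\varepsilon > 0 > \varepsilon'$. Let $\Gamma = PSL_2(\mathcal{O}_K)$, and let $X$ be the compactification of $\Gamma \backslash \mathbb{H}^2$ by the minimal resolution $S = \sum_k S_k$ of its cusps. The singularities of $X$ are quotient singularities of order two and three. There are $h(-3p)/2$ points of each of the types $(3;1,1)$ and $(3;1,2)$. Intersection numbers on $X$ are rational. If $L$ is the class of modular forms of weight two, then
$$K_X = L - S, \quad L \cdot S_k = 0, \quad K_X^2 = 4\zeta_K(-1) - l(p).$$
The involution $\sigma$ extends to $X$, and $X/\sigma$ is birational to $H_p$ (\cite{G}, chapter IX). \\

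\textbf{2.2 Hirzebruch--Zagier curves.} Let $\Lambda$ be the lattice of triples $u = (a,b,\lambda)$ with $a,b \in \mathbb{Z}$ and $\lambda \in p^{-1/2}\mathcal{O}_K$, with the quadratic form $Q(u) = p(ab - \lambda\lambda')$. A vector of positive norm defines the curve
$$\mathbb{H}_u = \{a\tau_1\tau_2 + \lambda\tau_1 + \lambda'\tau_2 + b = 0\} \subseteq \mathbb{H}^2.$$
We write $F_N \subseteq X$ for the closure of the image of all $\mathbb{H}_u$ with $u$ primitive of norm $N$, and we put $T_N = \sum_{r^2 | N} F_{N/r^2}$. The curves fixed pointwise by $\sigma$ are $F_1$ and $F_p$. \\

The stabilizer of $\mathbb{H}_u$ in $\Gamma$ contains, with index at most two, the norm one group of a quaternion order of reduced discriminant $N$. The \textbf{volume} $v$ of a component $F$ of $F_N$ is its hyperbolic area divided by $2\pi$, and $L \cdot F = 2v$. If $p | N$, then every component has volume at least $(p-1)/12$. If $p \nmid N$, then $F_N$ is nonempty exactly when $\chi(N) = 1$. In that case it is irreducible (Franke, \cite{F}) and has volume
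\begin{equation}\label{vol} v_N = \frac{N}{6} \prod_{\ell | N} \Big( 1 + \frac{\chi(\ell)}{\ell} \Big), \end{equation}
where $\ell$ runs through primes. \\

For $z \in \mathbb{H}^2$, the vectors whose equation is satisfied at $z$ form a positive-definite lattice $\Lambda_z$ of rank at most two. Since $Q$ has rank one modulo $p$, every binary sublattice of $\Lambda$ has discriminant divisible by $p$. Therefore:
\begin{equation}\label{meet} \text{two distinct branches of $F_M$ and $F_N$ can meet in $\mathbb{H}^2$ only if $4MN \ge 3p$.} \end{equation}
Under $z \mapsto \Lambda_z$, the points of type $(3;1,1)$ correspond to the proper classes of forms of discriminant $-3p$ that represent quadratic residues mod $p$. The stabilizer of such a point preserves every branch through it. For $\chi(N) = 1$, the number of branches of $F_N$ through these points is
\begin{equation}\label{rho} \#\{x \bmod 2N: \; x^2 \equiv -3p \; (4N)\}. \end{equation}
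Finally, suppose $\chi(N) = 1$ and $4N < p-1$. The formula of Hirzebruch and Zagier says that $F_p \cdot T_N$ is the Hurwitz class number $H(4N)$, so
\begin{equation}\label{nu} F_p \cdot F_N = h'(-4N) + \begin{cases} h'(-N): & N \equiv 3 \, (4) \\ 0: & \text{otherwise.} \end{cases} \end{equation}
Here $h' = h$, except that $h'(-3) = 1/3$ and $h'(-4) = 1/2$. \\

\textbf{2.3 Cusps.} To each cusp belongs a fractional ideal, and we divide the norms of its elements by the norm of the ideal. The curves $S_k$ over that cusp correspond, modulo squares of units, to the lattice points $A_k$ on the boundary of the convex hull of the totally positive elements. We have $A_{k-1} + A_{k+1} = b_k A_k$ with $b_k \ge 2$, and $-S \cdot S_k = b_k - 2$. The norm of $xA_k + yA_{k+1}$ is an integral form $N_k x^2 + R_k xy + N_{k+1}y^2$ of discriminant $p$, and
\begin{equation}\label{bk} R_k > \sqrt{p}, \qquad \frac{\sqrt{p}}{N_k} < b_k < \frac{\sqrt{p}}{N_k} + 2. \end{equation}

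A branch of $F_N$ at the cusps is given by an integer $r \ge 1$, a primitive $r$-th root of unity $\zeta$, and an element
$$A = xA_k + yA_{k+1}, \quad x \ge 1, \; y \ge 0, \; \gcd(x,y) = 1,$$
of norm $N/r^2$. It meets $S_k$ and $S_{k+1}$ with multiplicities $x$ and $y$. If $y = 0$, then it crosses $S_k$ at the point with coordinate $\zeta$; otherwise it passes through the node. Taking all cusps together, the elements $A$ of a given norm are in bijection with the primitive ideals of that norm. \\

The intersection matrix of the $S_k$ is negative-definite. Hence a divisor supported on $S$ is effective if it has nonpositive degree on every $S_k$. In particular, the unique divisor $T_n^c = T_n + \sum_k a_k S_k$ that is orthogonal to all $S_k$ is effective. \\

\textbf{2.4 Relations from Borcherds products.} For every curve $C \subseteq X$, the series
$$f(\tau) = \sum_{n=0}^{\infty} a(n) q^n = -\frac{L \cdot C}{4} + \sum_{n=1}^{\infty} (T_n^c \cdot C) \, q^n$$
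is a modular form of weight two for $(\Gamma_0(p),\chi)$, with $a(n) = 0$ whenever $\chi(n) = -1$. This is the theorem of Hirzebruch and Zagier \cite{HZ1}, in the form that Borcherds \cite{B} deduced from the divisors of his products. See also section 3 of \cite{Br}.

\begin{lem}\label{identity} Let $t = p^{-1/4}$. For every curve $C \subseteq X$,
$$L \cdot C = 2\sum_{m=1}^{\infty} e^{-2\pi m t} \, T_{pm}^c \cdot C + 2\sum_{n=1}^{\infty} e^{-2\pi n t^3} \, T_n^c \cdot C.$$
\end{lem}
\begin{proof} By lemma 3 of \cite{BB}, the vanishing of $a(n)$ for $\chi(n) = -1$ implies that
$$\sum_{m=0}^{\infty} a(pm) q^m = p^{-1/2} \tau^{-2} f\Big( -\frac{1}{p\tau} \Big).$$
At $\tau = it$ the right side equals $-f(it^3)$. Collecting the two constant terms gives the claim.
\end{proof}

\section{The symmetric surface and its exceptional curves}

\textbf{3.1 The quotient.} A point of type $(3;1,1)$ that is fixed by $\sigma$ has an ambiguous form, which represents $1$ or $3$. So the fixed points of this type are the one on $F_1$ and, if $\chi(3) = 1$, the one on $F_3$. Let $X' \to X$ resolve all the other points of type $(3;1,1)$, and let $E = \sum_i E_i$ be the sum of the resulting $(-3)$-curves. From now on $F_N$ means the strict transform on $X'$, while $L$ and $T_n^c$ mean the pullbacks. Put $Z = X'/\sigma$.

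\begin{lem} The surface $Z$ has only Du Val singularities. Its canonical class pulls back to
$$D = L - S - \tfrac{1}{3}E - F_1 - F_p.$$
\end{lem}
\begin{proof} Smooth points of $X'$ map to smooth points or nodes. Let $G$ be the stabilizer in $\langle \Gamma,\sigma \rangle$ of an elliptic point that has not been resolved. If $G \subseteq \Gamma$, then the singularity is $A_1$ or $A_2$. Any $g \in G \smallsetminus \Gamma$ acts antidiagonally on the tangent space, so $g^2$ is a scalar of order at most three. If some $g^2$ has order two, then $G$ is cyclic of order four and the singularity is $A_3$. If some $g^2$ has order three, then $G$ is generated by that scalar and a reflection, and the singularity is $A_2$. Otherwise $G$ is generated by reflections and the quotient is smooth. The formula for $D$ is the ramification formula.
\end{proof}

We will use a standard fact about surfaces with Du Val singularities. An irreducible curve $C$ with $K \cdot C = -1$ and $C^2 = -1/n$ contracts to a smooth point, with discrepancy $n$, and on minimal resolutions this contraction consists of $n$ blow-downs. Indeed, the strict transform of $C$ is a $(-1)$-curve. Negative-definiteness forces the $(-2)$-curves connected to it to form a chain that it meets at one end. \\

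\textbf{3.2 A chain at the cusp.} Let $\beta \ge 99$ be the largest odd integer below $\sqrt{p}$. The elements
$$A^{(j)} = \varepsilon \, \frac{\sqrt{p} + j}{2}, \quad j \; \text{odd}, \; |j| \le \beta,$$
are exactly the totally positive integers $A$ with $\mathrm{Tr}(A / \varepsilon\sqrt{p}) = 1$. They therefore make up one edge of the convex hull at the cusp $\infty$. The corresponding curves $S^{(j)}$ have $N_k = (p - j^2)/4$. They satisfy $b_k = 2$ for $|j| < \beta$ and $b_k \ge 3$ for $j = \pm\beta$. The involution exchanges $S^{(j)}$ and $S^{(-j)}$. The only branch of $F_p$ at the cusps belongs to $A^{(1)} + A^{(-1)}$. \\

The image of $S^{(1)}$ in $Z$ is thus a $(-1)$-curve, and it is followed by the $(-2)$-curves coming from $S^{(3)},\ldots,S^{(\beta-2)}$. We contract this chain of $(\beta-1)/2$ curves and call the result $Z_1$. The canonical class of $Z_1$ pulls back to
$$D_1 = D - \sum_k m_k S_k, \qquad m_k = \begin{cases} (\beta - |j|)/2: & S_k = S^{(j)} \\ 0: & \text{otherwise.} \end{cases}$$
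Note that $m_k > 0$ implies $N_k > \beta - 1 \ge 98$. \\

\textbf{3.3 Curves of small volume.} We say that a row of Table 1 \textbf{applies} if the prime divisors of $M$ that are inert in $K$ are exactly those listed. Let $\mathcal{M}$ be the set of $M$ whose row applies. The columns are $v = v_M$, $c = S \cdot F_M$, $\rho = E \cdot F_M$ and $\nu = F_p \cdot F_M$. They are computed from \eqref{vol}, section 2.3, \eqref{rho} and \eqref{nu}. (The points of order three on $F_1$ and $F_3$ were not resolved.)

\begin{table}[ht]
\centering
\begin{tabular}{cc|cccc|cc||cc|cccc|cc}
$M$ & inert & $v$ & $c$ & $\rho$ & $\nu$ & $n_M$ & $\mu_M$ & $M$ & inert & $v$ & $c$ & $\rho$ & $\nu$ & $n_M$ & $\mu_M$ \\ \hline
1 & -- & 1/6 & 1 & 0 & 1/2 & 3 & 7 & 9 & 3 & 1 & 2 & 0 & 2 & 2 & 2 \\
2 & -- & 1/2 & 2 & 0 & 1 & 4 & 4 & 10 & 2, 5 & 2/3 & 0 & 4 & 2 & 1 & 1 \\
3 & -- & 2/3 & 2 & 0 & 4/3 & 3 & 3 & 11 & -- & 2 & 2 & 0 & 4 & 1 & 1 \\
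4 & -- & 1 & 3 & 0 & 1 & 2 & 2 & 12 & 2 & 4/3 & 2 & 2 & 2 & 1 & 1 \\
4 & 2 & 1/3 & 1 & 2 & 1 & 3 & 4 & 14 & 2, 7 & 1 & 0 & 0 & 4 & 2 & 2 \\
5 & -- & 1 & 2 & 0 & 2 & 2 & 2 & 15 & 3, 5 & 4/3 & 0 & 2 & 4 & 1 & 1 \\
6 & -- & 2 & 4 & 0 & 2 & 1 & 1 & 16 & 2 & 4/3 & 2 & 2 & 2 & 1 & 1 \\
6 & 2, 3 & 1/3 & 0 & 2 & 2 & 3 & 4 & 20 & 2 & 2 & 2 & 0 & 4 & 1 & 1 \\
7 & -- & 4/3 & 2 & 2 & 2 & 1 & 1 & 24 & 2, 3 & 4/3 & 0 & 2 & 4 & 1 & 1 \\
8 & -- & 2 & 4 & 0 & 2 & 1 & 1 & 26 & 2, 13 & 2 & 0 & 0 & 6 & 1 & 1 \\
9 & -- & 2 & 4 & 0 & 2 & 1 & 1 & 36 & 2, 3 & 2 & 2 & 0 & 4 & 1 & 1
\end{tabular}
\medskip
\caption{The modular curves that are contracted.}
\end{table}

Multiplying out the local factors in \eqref{vol} shows that the table contains every $N$ with $\chi(N) = 1$ and $v_N \le 2$, with three exceptions. These are $N = 21, 22, 30$, with inert primes $\{3,7\}$, $\{2,11\}$, $\{2,3\}$ respectively, and with
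\begin{equation}\label{three} (v,c,\rho,\nu) = (2,0,0,4), \quad (5/3,0,4,2), \quad (2,0,0,4). \end{equation}

\begin{lem}\label{contract} The images in $Z_1$ of the curves $F_M$, $M \in \mathcal{M}$, contract to distinct smooth points. In the inert rows $M = 4$ and $M = 6$, the image of the two curves $E_i$ that meet $F_M$ can be contracted afterwards. Let $Z^0$ be the resulting surface.

On minimal resolutions, $Z_1 \to Z^0$ consists of $n_M$ blow-ups over the image of each $F_M$. The canonical class of $Z^0$ pulls back to $P = L - B$ on $X'$, where
$$B = F_p + \sum_{M \in \mathcal{M}} \mu_M F_M + \sum_i e_i E_i + \sum_k (1 + m_k) S_k.$$
Here $e_i = 4/3$ if $E_i$ is contracted, and $e_i = 1/3$ otherwise.
\end{lem}
\begin{proof} Since $4 \cdot 36^2 < 3p$, statement \eqref{meet} shows that no two branches of the curves $F_M$, $M \le 36$, meet in $\mathbb{H}^2$. Since $R_k > 36$, all of their branches at the cusps have $y = 0$, so they cross $S$ transversally in distinct points. These curves are therefore embedded, pairwise disjoint, and disjoint from the chain of section 3.2. Adjunction gives
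$$F_M^2 = -v - \rho/3.$$
For $M \ne 1$, every row of the table has
$$D \cdot F_M = 2v - c - \rho/3 - \nu = -2.$$
The curve $F_M$ is a double cover of its image, so the image has canonical degree $-1$ and square $-1/n$ with $n = 2/(v + \rho/3)$. Contracting it gives $n_M = \mu_M = n$, except in the inert rows $M = 4, 6$.

In those two rows $n = 2$. The two curves $E_i$ meeting $F_M$ are exchanged by $\sigma$, and their image has square $-3 + 2$ and canonical degree $1 - 2$ after the first contraction. Contracting it adds $1$ to $n_M$ and to $e_i$, and adds $2$ to $\mu_M$.

For $M = 1$ we have $D \cdot F_1 = \frac13 - 1 + \frac16 - \frac12 = -1$. The image of $F_1$ pulls back to $2F_1$ and has square $-1/3$. Hence $n_1 = 3$ and $\mu_1 = 1 + 2 \cdot 3$.
\end{proof}

Let $W$ be the minimal resolution of $Z^0$. As $Z^0$ has Du Val singularities, $K_W$ is the pullback of $K_{Z^0}$.

\begin{lem}\label{chern} The number $K_W^2$ is given by \eqref{K2}.
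\end{lem}
\begin{proof} Counting blow-downs gives $K_W^2 = D^2/2 + (\beta-1)/2 + \sum_{M \in \mathcal{M}} n_M$. There are $(h(-3p) - 3 - \chi(3))/2$ curves $E_i$, so
$$K_{X'}^2 = 4\zeta_K(-1) - l(p) - \frac{h(-3p) - 3 - \chi(3)}{6}.$$
The curve $F_p$ has volume $(p+1)/12$ and passes once through a node of $S$. In $\mathbb{H}^2$ it has two branches over each of $h(-4p)/2$ points of order two, three branches over each point of type $(3;1,2)$, and no other crossings (\cite{H1}, \cite{HZ1}). By adjunction,
$$K_{X'} \cdot F_p = \frac{p+1}{6} - 2, \qquad F_p^2 = 1 - \frac{p+1}{12} + \frac{h(-4p)}{2} + h(-3p).$$
We also have $K_{X'} \cdot F_1 = -2/3$, $F_1^2 = -1/6$ and $F_1 \cdot F_p = 1/2$. Now expand $D^2 = (K_{X'} - F_1 - F_p)^2$.
\end{proof}

\begin{ex} The prime $p = 313$ is outside our range, but it provides a check on the formula. Here $\zeta_K(-1) = 100/3$, $l(p) = 65$, $h(-3p) = h(-4p) = 8$ and $\beta = 17$. The rows that apply are $M = 1,2,3,4,6,8,9,11$, with $\sum n_M = 16$. The right side of \eqref{K2} is $-22 + 8 + 16 = 2$, which agrees with \cite{HV2}.
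\end{ex}

\section{The minimal model of $H_p$}

We treat the irreducible curves of $X'$ in three groups: the resolution curves $S_k$ and $E_i$, the components of the $F_N$, and all others. We begin with the last group.

\begin{lem}\label{generic} Let $C \subseteq X'$ be an irreducible curve that is not contained in $S$, in $E$, or in any $F_N$. Then $P \cdot C \ge 0$.
\end{lem}
\begin{proof} Let $t = p^{-1/4} < 1/10$. Every term in Lemma \ref{identity} is nonnegative for $C$. So for any $n_0$ we have $L \cdot C \ge G \cdot C$, where
$$G = 2e^{-2\pi t} \, T_p^c + 2\sum_{n \le n_0} e^{-2\pi n t^3} \, T_n^c.$$
It is enough to show that $G - B$ is effective for large $n_0$. The estimates of infinite sums below are strict and there are finitely many of them, so we may check them with $n_0 = \infty$. \\

Case 1: the modular curves. The coefficient of $F_p$ in $G$ is at least $2e^{-\pi/5} > 1$. By Poisson summation, the coefficient of $F_M$ is at least
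$$2\sum_{r=1}^{\infty} e^{-2\pi M r^2 t^3} \ge (2Mt^3)^{-1/2} - 1 > \sqrt{500/M} - 1.$$
This exceeds $8$ for $M \le 6$ and exceeds $2$ for $M \le 36$, so it exceeds $\mu_M$. \\

Case 2: the curves $E_i$. Let $E_i$ lie over the point $z$. Each pair $\pm u \in \Lambda_z$ of norm $n$ contributes $1/3$ to the coefficient of $E_i$ in $T_n^c$. Since $\Lambda_z$ has discriminant $-3p$, Poisson summation shows that the coefficient of $E_i$ in $G$ is at least
$$\frac13 \sum_{0 \ne u \in \Lambda_z} e^{-2\pi Q(u) t^3} \ge \frac13 \Big( \frac{1}{t^3 \sqrt{3p}} - 1 \Big) > \frac13 \Big( \frac{10}{\sqrt{3}} - 1 \Big) > \frac43.$$

Case 3: the curves $S_k$. Write $G_S, B_S$ for the parts of $G, B$ supported on $S$, and $G_F, B_F$ for the parts supported on modular curves. By section 2.3 it suffices to prove that $(G_S - B_S) \cdot S_k \le 0$ for every $k$. Note that $G_S \cdot S_k = -G_F \cdot S_k$.

If $m_k > 0$, then $S_k$ is contracted in $Z^0$, so $B \cdot S_k = -P \cdot S_k = 0$. Therefore $(G_S - B_S) \cdot S_k = (B_F - G_F) \cdot S_k$, which is nonpositive by case 1.

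If $m_k = 0$, then $-B_S \cdot S_k \le -S \cdot S_k = b_k - 2$. Writing $d = b_k - 2$, we need $G_F \cdot S_k \ge d$, and we can assume $d \ge 1$. By \eqref{bk},
$$2\pi N_k t^3 < 2\pi t/d < \alpha, \quad \text{where} \; \alpha = 0.63/d.$$
The curve $T_{N_k r^2}$ crosses $S_k$ at all $r$-th roots of unity, so
$$G_F \cdot S_k \ge 2\sum_{r=1}^{\infty} r e^{-\alpha r^2}.$$
For $d = 1,2,3$, the terms $r = 1,2$ already give more than $1.3$, $2.5$ and $3.3$. For $d \ge 4$ we use that the sum of a nonnegative unimodal function is at least its integral minus its maximum. This gives
\[ 2\sum_{r=1}^{\infty} r e^{-\alpha r^2} \ge \frac{1}{\alpha} - \sqrt{\frac{2}{e\alpha}} > 1.58\,d - 1.09\sqrt{d} > d. \qedhere \]
\end{proof}

\begin{lem}\label{resolution} $P$ has nonnegative degree on every $E_i$ and every $S_k$.
\end{lem}
\begin{proof} The degree is zero on curves that are contracted in $Z^0$. Any other $E_i$ has $D \cdot E_i = 1$. By \eqref{meet} it meets at most one branch of one curve $F_M$, $M \in \mathcal{M}$, and the table shows that $\mu_M = 1$ for that curve. Hence $P \cdot E_i \ge 0$.

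Now suppose $m_k = 0$. Then $S_k$ is disjoint from $F_p$, and
$$P \cdot S_k = b_k - 2 - \sum_j m_j \, S_j \cdot S_k - \sum_{M \in \mathcal{M}} \mu_M \, F_M \cdot S_k.$$
The first sum vanishes unless $S_k = S^{(\pm\beta)}$, in which case $b_k \ge 3$. It then equals $1$, or $2$ if $S^{(\beta)} = S^{(-\beta)}$. In the latter case $S_k$ is the only curve of its cycle outside the chain, so it belongs to $A_k = 1$ and has $N_k = 1$.

By the table and section 2.3, the second sum vanishes unless $N_k \le 11$. If $N_k = 1$, then it comes from $M = 1,4,9,16,36$ and is at most $7 + 4 + 4 + 2 + 2 = 19$, while $b_k > 100$ by \eqref{bk}. If $2 \le N_k \le 11$, then it is at most $5$, while $b_k \ge 10$. In every case $P \cdot S_k \ge 0$.
\end{proof}

\begin{lem}\label{modular} No $(-1)$-curve on $W$ comes from a component of any $F_N$.
\end{lem}
\begin{proof} Suppose that a $(-1)$-curve $C$ comes from a component of $F_N$ of volume $v$. In particular $N \notin \mathcal{M}$. \\

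Step 1: we bound $N$. The normalization of the component is a congruence quotient of $\mathbb{H}$ with a map of degree at most two to $\mathbb{P}^1$. The bottom $\lambda_1$ of its nonzero Laplace spectrum is at least $21/100$, by \cite{LRS} and the Jacquet--Langlands correspondence. The inequality $\lambda_1 \cdot \mathrm{area} \le 8\pi \cdot \mathrm{degree}$ (see \cite{Z}, \cite{A}) gives $v \le 800/21 < 38.1$.

By section 2.2 it follows that $p \nmid N$ and that $F_N$ is irreducible. By \eqref{vol} we have $\varphi(N) \le 228$. Then $N$ has at most four prime factors, so
\begin{equation}\label{Nbound} N \le \tfrac{35}{8}\varphi(N) \le 997 \quad \text{and} \quad v \ge \tfrac{4}{105} N. \end{equation}

Step 2: we bound $D_1 \cdot F_N$ from below. Let $g$ and $c$ be the genus and the number of cusps of the normalization of $F_N$, and let $\rho = E \cdot F_N$. By Gauss--Bonnet, $2g - 2 \le v - c - 2\rho/3$. The curve $F_N$ is disjoint from $F_1$, and it does not meet $F_p$ on $S$.

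Suppose that vectors of norms $N$ and $p$ lie in some $\Lambda_z$. They span a form of discriminant $x^2 - 4Np$, which is negative and divisible by $p$. Since $4N < p$, this forces $x = 0$, so the vectors are orthogonal. Thus at most one branch of $F_p$ passes through a given point of a branch of $F_N$, and the reflection in the first preserves the second. It follows that $F_p \cdot F_N$ is at most the number of fixed points of $\sigma$ on the normalization of $F_N$, which is at most $2g+2$. If we define $\xi \ge 0$ by $\sum_k (1 + m_k) S_k \cdot F_N = c + \xi$, then
\begin{equation}\label{lower} D_1 \cdot F_N \ge 2v - c - \xi - \rho/3 - (2g+2) \ge v - \xi - 4. \end{equation}

Step 3: we bound $\xi$. If $m_k > 0$ and $N_k = (p-j^2)/4 \le 997$, then $|j| \ge 79$, and so $m_k/N_k < 2/(\beta + |j|) \le 1/89$. Also $R_k > 89$. The contribution of a branch $(r,\zeta,A)$ to $\xi$ is therefore an integer which satisfies
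$$(1+m_k)x + (1+m_{k+1})y - 1 \le m_k x^2 + xy + m_{k+1}y^2 \le \frac{N}{89r^2}.$$
Let $I(n)$ be the number of primitive ideals of norm $n$, and let $s$ be the number of split primes dividing $N$. Comparing local factors with \eqref{vol} gives
$$\xi \le \frac{1}{89} \sum_{r^2 | N} \varphi(r) \, I(N/r^2) \, \frac{N}{r^2} \le \frac{2^s \cdot 6v}{89}.$$
Here $s \le 3$, because four split primes would force $v \ge 96$. Hence $\xi \le 48v/89$.

Suppose $\xi > 0$. Then some branch has $N/r^2 \ge 89$, and so $r \le 3$. As $N/r^2$ is the norm of a primitive ideal, at most one inert prime divides $N$. Hence $v \ge N/12$, and $v - \xi \ge 41N/1068$. Together with \eqref{Nbound} this shows that in all cases
\begin{equation}\label{linear} v - \xi \ge \tfrac{4}{105} N, \qquad \text{and} \quad \xi = 0 \;\; \text{if} \;\; N < 89. \end{equation}

Step 4: we bound $D_1 \cdot F_N$ from above. The curve $C$ is smooth, so each blow-up raises the canonical degree of its strict transform by at most one. Let $\mathcal{M}_C$ be the set of $M \in \mathcal{M}$ for which $C$ passes through the image of $F_M$. Since $F_N$ is a double cover of its image, Lemma \ref{contract} gives $D_1 \cdot F_N \le -2 + 2\sum_{M \in \mathcal{M}_C} n_M$. With \eqref{lower} and \eqref{linear} we obtain
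\begin{equation}\label{upper} \tfrac{4}{105} N \le v - \xi \le 2 + 2\sum_{M \in \mathcal{M}_C} n_M. \end{equation}

Suppose that $\mathcal{M}_C$ is nonempty and let $M$ be its least element. Then the images of $F_M$ and $F_N$ in $X$ meet. They cannot meet on $S$, because a point of $S_k$ other than a node lies on at most one modular curve. So \eqref{meet} and \eqref{upper} give
$$7500 < MN \le \frac{105}{2} \, M \Big( 1 + \sum_{M' \ge M} n_{M'} \Big).$$
We may let $M'$ run over all nineteen values in the table, taking the larger $n_{M'}$ where there are two rows. Even then, $M(1 + \sum_{M' \ge M} n_{M'})$ is at most $126$, with equality at $M = 9$ and $M = 14$. The right side is at most $6615$, which is a contradiction.

So $\mathcal{M}_C$ is empty and $D_1 \cdot F_N = -2$. Now \eqref{upper} gives $N \le 52$, so $\xi = 0$ and $v \le 2$. Since $N \notin \mathcal{M}$, the curve $F_N$ is one of the three in \eqref{three}. Each of these has $D_1 \cdot F_N = 2v - c - \rho/3 - \nu = 0$, which is again a contradiction.
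\end{proof}

\begin{prop}\label{main} Let $p \equiv 1 \, (4)$ be a prime with $p > 10^4$. Then $K_W$ is nef. Hence $W$ is the minimal model of the Humbert surface $H_p$, and its Chern number is given by \eqref{K2}.
\end{prop}
\begin{proof} By Lemma \ref{generic}, $K_W$ has nonnegative degree on all but countably many curves, so $W$ is not birationally ruled. If $K_W$ were not nef, then $W$ would therefore contain a $(-1)$-curve. This curve is not contracted in $Z^0$, so it comes from an irreducible curve of $X'$ on which $P$ is negative. By Lemmas \ref{generic} and \ref{resolution}, that curve is a component of some $F_N$, which Lemma \ref{modular} rules out. The Chern number was computed in Lemma \ref{chern}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), no. 20, 1005--1011.

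\bibitem{B} R. Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. \textbf{97} (1999), 219--233.

\bibitem{Br} J. H. Bruinier, \emph{Hilbert modular forms and their applications}, in: The 1-2-3 of modular forms, Springer, 2008, 105--179.

\bibitem{BB} J. H. Bruinier and M. Bundschuh, \emph{On Borcherds products associated with lattices of prime discriminant}, Ramanujan J. \textbf{7} (2003), 49--61.

\bibitem{CE} H. Cohn and N. Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. \textbf{157} (2003), 689--714.

\bibitem{F} H.-G. Franke, \emph{Kurven in Hilbertschen Modulfl\"achen und Humbertsche Fl\"achen im Siegel-Raum}, Bonner Math. Schriften \textbf{104} (1978).

\bibitem{G} G. van der Geer, \emph{Hilbert modular surfaces}, Springer, 1988.

\bibitem{GV} G. van der Geer and A. Van de Ven, \emph{On the minimality of certain Hilbert modular surfaces}, in: Complex analysis and algebraic geometry, Iwanami Shoten, 1977, 137--150.

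\bibitem{He} C. F. Hermann, \emph{Thetareihen und modulare Spitzenformen zu den Hilbertschen Modulgruppen reell-quadratischer K\"orper}, Math. Ann. \textbf{277} (1987), 327--344.

\bibitem{H1} F. Hirzebruch, \emph{Hilbert modular surfaces}, Enseign. Math. \textbf{19} (1973), 183--281.

\bibitem{H2} F. Hirzebruch, \emph{Modulfl\"achen und Modulkurven zur symmetrischen Hilbertschen Modulgruppe}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{11} (1978), 101--165.

\bibitem{HV1} F. Hirzebruch and A. Van de Ven, \emph{Hilbert modular surfaces and the classification of algebraic surfaces}, Invent. Math. \textbf{23} (1974), 1--29.

\bibitem{HV2} F. Hirzebruch and A. Van de Ven, \emph{Minimal Hilbert modular surfaces with $p_g = 3$ and $K^2 = 2$}, Amer. J. Math. \textbf{101} (1979), 132--148.

\bibitem{HZ1} F. Hirzebruch and D. Zagier, \emph{Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus}, Invent. Math. \textbf{36} (1976), 57--113.

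\bibitem{HZ2} F. Hirzebruch and D. Zagier, \emph{Classification of Hilbert modular surfaces}, in: Complex analysis and algebraic geometry, Iwanami Shoten, 1977, 43--77.

\bibitem{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On Selberg's eigenvalue conjecture}, Geom. Funct. Anal. \textbf{5} (1995), 387--401.

\bibitem{Z} P. Zograf, \emph{A spectral proof of Rademacher's conjecture for congruence subgroups of the modular group}, J. Reine Angew. Math. \textbf{414} (1991), 113--116.

\end{thebibliography}

\end{document}
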